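\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\def\dd{\mathrm{d}}

\title{\bf Asymptotics of Severi Degrees\\ with Genus Proportional to the Square of the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find an asymptotic formula, with relative error $O(1/d)$, for the number of plane curves of degree $d$ and genus $g$ through $3d-1+g$ general points, valid whenever $g/d^2$ stays in a compact subset of $(0,1/2)$. Such formulae were previously available for fixed genus and for a fixed number of nodes. We show that G\"ottsche's generating series, known to be exact for up to $2d-2$ nodes, continues analytically along the whole positive axis and approximates the true generating polynomial there with exponentially small relative error. The proof adapts the contour method of Greenwood (2018) to a Cauchy integral whose dimension grows with $d$.
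\end{abstract}

\section{Introduction}

Let $N_{g,d}$ be the number of irreducible complex plane curves of degree $d$ and geometric genus $g$ through $3d-1+g$ general points. These curves have $\delta=\binom{d-1}{2}-g$ nodes. The Severi degree $N^{d,\delta}$ counts the $\delta$-nodal curves through the same points, with reducible curves allowed. Recursions for both numbers have been known since the work of Caporaso and Harris \cite{CH}, but their size has been understood only near the two ends of the range $0\le g\le\binom{d-1}{2}$. At one end the genus is fixed, and at the other the number of nodes is small. Most pairs $(g,d)$ lie in between, with $g$ and $\delta$ both of order $d^2$. For these pairs, we know of no earlier result giving even the exponential growth rate.

This paper determines the asymptotics in that middle range. We write $N^{d,\delta}$ as a coefficient of a function of $d$ variables and follow the plan that Greenwood \cite{Gre} used in two variables. The torus of the Cauchy integral is expanded to a minimal critical point, and a change of variables turns the integral there into a product of one-variable integrals. The main new difficulty is that an error of a constant factor in each variable would be fatal. Our method does not reach the range where $g\to\infty$ with $g=o(d^2)$.

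Section \ref{Background} reviews earlier work, and Section \ref{Main} states the results. They are proved in Sections \ref{Setup}--\ref{Analysis}, and Section \ref{Examples} gives two numerical examples.

\section{Historical Background}\label{Background}

We recall the analytic and the geometric results on which we build.

\subsection{Multivariate Cauchy Integrals}

Pemantle and Wilson \cite{PW} estimate the coefficients of a meromorphic function by pushing a torus outward until it meets the poles at a critical point. When $d$ sheets of poles cross transversally in $\mathbb C^d$, the main term is a monomial divided by a Jacobian determinant, just as in Good's form of Lagrange inversion \cite{Good}. The number of variables is fixed in these results.

Greenwood \cite{Gre} treated $H(x,y)^{-\beta}$ without Morse theory. He chose coordinates in which $H$ is nearly a function of one variable, wrapped an explicit contour around its zero, and showed that the integral is nearly a product. The remaining factor is a Fourier--Laplace integral. Our singularities are only poles. What we need from his approach is its explicitness, which lets us follow the dependence on the dimension.

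\subsection{Severi Degrees}

For fixed $g$, Di Francesco and Itzykson \cite{DI} conjectured that $N_{g,d}/(3d-1+g)!\sim a_gb^dd^{(5g-7)/2}$. Tian and Wei \cite{TW} proved this for $g\le1$, and Guo, Tian and Xu \cite{GTX} proved it for every fixed $g$. Zinger's survey \cite{Zin} describes the history and suggests that the formula \eqref{Gottsche} below could be useful for asymptotic questions.

For fixed $\delta$, Fomin and Mikhalkin \cite{FM} showed that $N^{d,\delta}$ agrees for large $d$ with a polynomial $N_\delta(d)$, the \emph{node polynomial}. G\"ottsche \cite{Got} had predicted the generating series of these polynomials. Put $D=q\,\frac{\dd}{\dd q}$ and
\[
DG_2=\sum_{w,l\ge1}w^2l\,q^{wl},\qquad \Delta=q\prod_{k\ge1}(1-q^k)^{24},\qquad Z_d(t)=\sum_\delta N^{d,\delta}t^\delta .
\]
The variables $t$ and $q$ will always be related by $t=DG_2(q)$, which maps $[0,1)$ diffeomorphically onto $[0,\infty)$. There are formal power series $B_1=1-q-5q^2+\cdots$ and $B_2=1+5q+2q^2+\cdots$ such that
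\begin{equation}\label{Gottsche}
Z_d(t)\equiv\Gamma_d(t)\pmod{t^{d+1}},\qquad
\Gamma_d(t):=\frac{(t/q)^{(d+1)(d+2)/2}\,B_1^9\,B_2^{-3d}}{(\Delta\cdot D^2G_2/q^2)^{1/2}} .
\end{equation}
The form of $\Gamma_d$ was proved by Tzeng \cite{Tze}, and the range $\delta\le d$ is due to Kool, Shende and Thomas \cite{KST}. Thus $N_\delta(d)=[t^\delta]\Gamma_d$. Kleiman and Shende \cite{KS} extended the equality $N^{d,\delta}=N_\delta(d)$ to $\delta\le2d-2$. The polynomial $Z_d$ has degree $\binom d2$, so these theorems describe a vanishing fraction of its coefficients.

\section{Main Result: Curves with a Quadratic Number of Nodes}\label{Main}

Define $m(q)=D\log DG_2$ and $V(q)=Dm$. These are the mean and variance of a nondegenerate distribution on the positive integers. Hence $V>0$ on $(0,1)$, and $m$ increases from $1$ to $\infty$.

\begin{theorem}\label{MainResult}
The series $B_1$ and $B_2$ converge near $0$ and continue to positive real-analytic functions on $[0,1)$. Let $d\to\infty$ with $g/d^2$ in a compact subset of $(0,1/2)$. Put $P=3d-1+g$, and define $q\in(0,1)$ by $m(q)=d(d+3)/(2P)$. Then, uniformly,
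\[
N_{g,d}=\frac{(DG_2)^{P}}{q^{d(d+3)/2}}\cdot\frac{B_1^9}{B_2^{3d}}
\sqrt{\frac{D^2G_2}{2\pi PV\Delta}}\;
\exp\left(-\frac{9d^2(D\log B_2)^2}{2PV}\right)\bigl(1+O(d^{-1})\bigr),
\]
with all functions evaluated at $q$. The same formula holds for $N^{d,\delta}$, where $\delta=\binom{d-1}2-g$.
\end{theorem}

We deduce this from a more precise statement about $Z_d$, in which $\Gamma_d$ is defined by analytic continuation.

\begin{theorem}\label{Poly}
For every $T>0$ there are a complex neighborhood of $[0,T]$ and a constant $c>0$ such that $Z_d(t)=\Gamma_d(t)\bigl(1+O(e^{-cd})\bigr)$ uniformly on that neighborhood.
\end{theorem}

In particular, the node polynomials remain accurate far beyond the range where they are known to be exact.

\begin{corollary}\label{Node}
There is $c>0$ such that $N^{d,\delta}=N_\delta(d)\bigl(1+O(e^{-cd})\bigr)$ uniformly for $\delta\le cd^2$.
\end{corollary}

\section{Proof Set-Up}\label{Setup}

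The argument has four steps.
\begin{enumerate}
\item In this section, we express $Z_d(t)$ as a coefficient of a function of $d$ variables and locate the critical point. Its residue is an explicit function $R_d(t)$.
\item In Section \ref{Formal}, we show that the Taylor coefficients of $Z_d/R_d$ at $t=0$ stabilize as $d$ grows.
\item In Sections \ref{Expand} and \ref{Pieces}, we expand the torus and prove that $|Z_d/R_d|\le e^{o(d)}$ for complex $t$ near $[0,T]$. This is the heart of the proof.
\item In Section \ref{Analysis}, the Schwarz lemma combines the last two facts into Theorem \ref{Poly}. A Fourier--Laplace integral in $t$ then gives Theorem \ref{MainResult}.
\end{enumerate}
We fix $T\ge1$. Positive constants $C,c,\gamma$ may depend on $T$ but never on $d$, and $C,c$ may change from line to line.

\subsection{A Multivariate Generating Function}

An \emph{edge} is a pair $e=(I,w)$, where $I$ is a nonempty interval in $\{1,\dots,d\}$ and $w$ is a positive integer, with $w=1$ if $d\in I$. We write $e\ni j$ if $j\in I$. The edge has vector $v_e=w\mathbf 1_I$ and \emph{area} $|e|=w|I|$. At most $k^2$ edges of area $k$ contain a given $j$. Set
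\[
S_j(t,z)=\sum_{e\ni j}w^2t^{|e|-1}z^{v_e},\qquad f=(1,2,\dots,d).
\]

\begin{lemma}\label{GF}
We have $Z_d(t)=[z^f]\prod_{j=1}^d(1-S_j(t,z))^{-1}$.
\end{lemma}

\begin{proof}
We use the floor diagram formula of Brugall\'e and Mikhalkin \cite{BM}, in the form of \cite[Corollary 1.9]{FM}. A floor diagram is a multigraph, possibly disconnected, on the floors $1,\dots,d$. Its arcs are directed upward and have positive integer weights, and the net outflow at each floor is at most $1$. Unbounded arcs of weight $1$ are added to make each net outflow exactly $1$. A marking places one point on every arc and linearly orders the points and floors, compatibly with the directions, up to automorphisms fixing the floors. The formula says that $N^{d,\delta}$ counts marked diagrams with $\binom{d+1}2-\delta$ arcs in all, each weighted by the product of the squares of its arc weights.

Call the space just above floor $j$ the $j$th gap. An arc is described by its weight and the interval of gaps that it crosses, that is, by an edge. Listing the points in gap $j$ in order gives a word whose letters are edges containing $j$. This identifies marked diagrams with $d$-tuples of words for which the vectors $v_e$ of all the letters sum to $f$. The areas then sum to $\binom{d+1}2$, so $\delta=\sum(|e|-1)$.
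\end{proof}

Closely related encodings appear in \cite{BCK,CP}.

\subsection{Locating the Critical Point}

The critical point is a solution $z=z(t)$ of $S_1=\dots=S_d=1$. At such a point, put
\begin{equation}\label{Defs}
\nu_e=w^2t^{|e|-1}z^{v_e},\qquad M_{jl}=\sum_{e\ni j,\,l}w\nu_e,\qquad
R_d(t)=\frac{z^{-f}}{\det M}.
\end{equation}
Thus $\sum_{e\ni j}\nu_e=1$ and $M_{jl}=z_l\,\partial S_j/\partial z_l$. A superscript $0$ will denote a value at a real point $t_0\in[0,T]$, and $M_{YY}$ is the principal submatrix on a set $Y$.

\begin{lemma}\label{Crit}
For $t\in[0,T]$ there is a unique positive solution $z(t)$, and $tz_j\le\bar p$ for $j<d$, where $\bar p<1$ depends only on $T$. For some $\epsilon_0>0$ independent of $d$, the solution extends holomorphically to the $\epsilon_0$-neighborhood of $[0,T]$. For $|t-t_0|<\epsilon_0$, the following hold.
\begin{enumerate}
\item[(a)] $|\log z_j|\le C$, $\ |\nu_e|\le Ce^{-3\gamma|e|}$, and $|\nu_e-\nu_e^0|\le C|t-t_0|e^{-3\gamma|e|}$.
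\item[(b)] For every $Y$, the entries of $M^0_{YY}$ and of its inverse are $O(e^{-\gamma|j-l|})$, and $M_{YY}$ and its inverse have operator norm at most $C$.
\item[(c)] $\log\det M$ and $\log R_d$ are holomorphic, of sizes $O(d)$ and $O(d^2)$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\in[0,T]$. The function $\sum_ewt^{|e|-1}z^{v_e}-\sum_j\log z_j$ is strictly convex in $\log z$. It tends to infinity at the boundary of its domain $\{tz_j<1\text{ for }j<d\}$ and at infinity, and its gradient is $(S_j-1)_j$. This gives existence and uniqueness.

Write $p_j=tz_j$. The equation $S_j=1$ implies $z_j\le1$, and for $j<d$ it implies $\sum_ww^2p_j^w\le T$. So $p_j\le\bar p<1$ for $j<d$, and $p_d\le T$. For $e\ni j$ we have $\nu_e=w^2z_jp^{v_e-\mathbf 1_{\{j\}}}$. This shows that $\nu_e\le Cw^2\bar p^{\,|e|}$ and that $1=S_j\le Cz_j$.

It follows that the entries of $M^0$ decay exponentially away from the diagonal. Also $M^0$ is a sum of positive semidefinite matrices, one for each edge, so $M^0\succeq\operatorname{diag}(z_j)\succeq c$. Conjugating $M^0_{YY}$ by $\operatorname{diag}(e^{\gamma|j-l|})_j$, with $l$ fixed, changes it by $O(\gamma)$ in operator norm. For small $\gamma$ the conjugate therefore has a bounded inverse, which proves the decay of $(M^0_{YY})^{-1}$. (This is the argument of Combes and Thomas \cite{CT}.)

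The map $(t,\log z)\mapsto(S_j)_j$ is holomorphic and bounded, in the supremum norm, on a ball of fixed radius about $(t_0,\log z^0)$. Its derivative in $\log z$ at the center is $M^0$, whose inverse is bounded in that norm. The implicit function theorem continues $z(t)$ to a disc of fixed radius. These continuations agree on the real axis, and hence on overlaps. Cauchy's estimates give (a), after decreasing $\gamma$. Finally, $M-M^0$ has operator norm $O(|t-t_0|)$. For small $\epsilon_0$, the numerical range of every $M_{YY}$ thus lies in a fixed compact subset of the right half-plane. This completes (b) and gives (c).
\end{proof}

\subsection{Checking the Direction}

The critical point can control the coefficient of $z^f$ only if $f$ is a positive combination of the normals to the $d$ sheets of poles. We need this with uniform bounds.

\begin{lemma}\label{Direction}
For $t_0\in[0,T]$, the vector $n=(M^0)^{-1}f$ satisfies $cj\le n_j\le Cj$.
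\end{lemma}

\begin{proof}
The bound $|n_j|\le Cj$ follows from Lemma \ref{Crit}(b). Write $M^0=\sum_Ic_I\mathbf 1_I\mathbf 1_I^{\mathsf T}$, where $c_I=\sum_ww\nu^0_{(I,w)}$. Adding an endpoint $j<d$ to an interval multiplies $c_I$ by at most $\bar p$.

Let $(Lx)_j=2x_j-x_{j-1}-x_{j+1}$ for $j<d$ and $(Lx)_d=x_d-x_{d-1}$, with $x_0=0$. Then $L$ is positive definite and $Lf=(0,\dots,0,1)$. The off-diagonal entries of $K=LM^0$ are
\[
K_{jk}=\begin{cases}
\sum_{l\ge k}(c_{[j,l]}-c_{[j+1,l]}),&j<k,\\
\sum_{i\le k}(c_{[i,j]}-c_{[i,j-1]}),&k<j<d,\\
-\sum_{i\le k}c_{[i,d-1]},&k<j=d.
\end{cases}
\]
All are nonpositive, and $K_{jk}\le-(1-\bar p)c_{\{k\}}\le-c$ when $|j-k|=1$. As a product of two positive definite matrices, $K$ has positive eigenvalues. If we write $K=sI-K'$ with $K'$ entrywise nonnegative, the Perron root of $K'$ is therefore less than $s$, and $K^{-1}$ is entrywise nonnegative.

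Since $Kn=Lf\ge0$, we get $n\ge0$. The same inequality, with $K_{jj}\le C$, gives $n_j\ge cn_k$ whenever $|j-k|=1$. In the identity $j=\sum_lM^0_{jl}n_l$, the terms with $|l-j|$ larger than a suitable constant sum to at most $j/2$. So $n_l\ge cj$ for some $l$ at bounded distance from $j$, and hence $n_j\ge cj$.
\end{proof}

\section{Approximating with a Product Integral}\label{Product}

Put $Q_d=Z_d/R_d$. The goal of this section is the following lemma.

\begin{lemma}\label{Key}
The coefficient $[t^k]\log Q_d$ is the same for all $d\ge4k$. Moreover, there is $\epsilon>0$ such that, for large $d$, we have $|Q_d|\le\exp(C\log^4d)$ on the $\epsilon$-neighborhood $\Omega$ of $[0,T]$.
\end{lemma}

\subsection{When $t$ is a Formal Variable}\label{Formal}

We prove the first assertion. The locality of logarithms used here is also the basis of \cite{BCK,Liu}.

Give each edge with $|e|\ge2$ its own variable $t_e$, so that $S_j=z_j+\sum t_ez^{v_e}$, where the sum is over those edges containing $j$. Lemma \ref{GF} and \eqref{Defs} then define formal series $Z$ and $R$ in the $t_e$, which specialize to $Z_d$ and $R_d$ at $t_e=w^2t^{|e|-1}$. A monomial $\prod t_e^{a_e}$ has \emph{load} $\ell=\sum a_ev_e$. Call it \emph{overloaded} if $\ell_j>j$ for some $j$.

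The coefficient of this monomial in $\prod(1-S_j)^{-1}$ is a linear combination of functions $\prod_jz_j^{\ell_j}(1-z_j)^{-k_j-1}$ with $k_j\ge0$. If $\ell_j\le j$, the residues of $z_j^{\ell_j-j-1}(1-z_j)^{-k_j-1}$ at $0$ and at $1$ sum to zero. So a monomial that is not overloaded has the same coefficient in $Z$ as in
\[
\frac{(-1)^d}{(2\pi i)^d}\oint_{|z_1-1|=\dots=|z_d-1|=1/2}\frac{z^{-f}}{\prod_j(1-S_j)}\prod_j\frac{\dd z_j}{z_j}.
\]
When finitely many $t_e$ are nonzero and these are small, this integral is the local residue at the critical point, namely $R$. Divisors of a monomial that is not overloaded are not overloaded either. Hence only overloaded monomials occur in $\log(Z/R)$.

Suppose the edges with $t_e\ne0$ fall into two groups covering disjoint sets of indices. Then both $Z$ and $R$ factor accordingly. So the edges of any monomial in $\log(Z/R)$ cover an interval. A monomial contributing to $t^k$ has total area at most $2k$, since $|e|\le2(|e|-1)$. If it is overloaded at $j$, then $j<2k$, and its interval lies in $[1,4k-2]$. For $d\ge4k$, neither the set of these monomials nor their coefficients depend on $d$. This proves the first assertion.

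\subsection{Expanding the Torus}\label{Expand}

Let $\lambda>0$ be a small constant, to be chosen below. Until then, $C$ and $c$ do not depend on $\lambda$. Take $\epsilon=\min(\epsilon_0,\lambda^2)$, $t_0\in[0,T]$ and $|t-t_0|<\epsilon$. In the Cauchy integral for Lemma \ref{GF}, replace $z_j$ by $z_j(t)e^{i\theta_j}$, and write
\[
\theta=\alpha+i\sigma,\qquad u=M^0\sigma,\qquad y_j(\theta)=1-\sum_{e\ni j}\nu_ee^{iv_e\cdot\theta}.
\]
The poles are the sets $\{y_j=0\}$. We work on the region $\mathcal D$ where $\alpha\in(\mathbb R/2\pi\mathbb Z)^d$ and all $|u_j|<2\lambda$. There $\|\sigma\|_\infty\le C\lambda$, so the factors $e^{-v_e\cdot\sigma}$ are absorbed by the decay of $\nu_e$.

Since $\sum_{e\ni j}\nu_e^0\,v_e\cdot\sigma=u_j$, Taylor expansion in $\sigma$ and Lemma \ref{Crit}(a) give
\begin{equation}\label{Basic}
\sum_{e\ni j}|\nu_e|e^{-v_e\cdot\sigma}\le1-u_j+C\lambda^2,\qquad
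\re y_j\ge u_j+c(1-\cos\alpha_j)-C\lambda^2 .
\end{equation}
The cosine term comes from the edge $(\{j\},1)$; the corresponding terms for the other edges are nonnegative. Thus $|y_j|\ge\lambda/4$ wherever $u_j\ge\lambda/2$. Every torus with a fixed $u\in[\lambda/2,\lambda]^d$ lies in the domain of convergence, and on any of them,
\[
Q_d=\frac{\det M}{(2\pi)^d}\int\Phi,\qquad
\Phi=\frac{e^{-if\cdot\theta}}{y_1\cdots y_d}\,\dd\theta_1\wedge\dots\wedge\dd\theta_d .
\]

We now push the torus outward. In each variable, the contour will either circle the pole or pass beyond it. It is convenient to describe this with smooth cutoffs, as is done for residue currents \cite{Pas}. Let $\rho=d^{-3}$. Choose smooth nondecreasing functions $\chi$ and $\kappa$, where $\chi$ rises from $0$ to $1$ on $[-\lambda,-\lambda/2]$ and $\kappa$ rises from $0$ to $1$ on $[\rho/2,\rho]$. For large $d$, we may assume that both derivatives are at most $4/\rho$. Put $\psi_j=\chi(u_j)\kappa(|y_j|)$.

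\begin{lemma}\label{Stokes}
We have $\int\Phi=\pm\int_{\mathcal D}\Phi\wedge\dd\psi_1\wedge\dots\wedge\dd\psi_d$.
\end{lemma}

\begin{proof}
Let $\tilde\psi_j$ be a smooth function of $u_j$ rising from $0$ to $1$ on $[\lambda/2,\lambda]$. With $\tilde\psi_j$ in place of $\psi_j$, the identity follows from Fubini's theorem. Both $\psi_j$ and $\tilde\psi_j$ vanish near $\{y_j=0\}$, vanish for $u_j\le-\lambda$, and equal $1$ for $u_j\ge\lambda$. Exchange them one index at a time. The change at step $j$ is, up to sign, the integral of $\Phi\wedge\dd\eta$, where $\eta$ is $\psi_j-\tilde\psi_j$ times the other $d-1$ differentials. The form $\eta$ has compact support in $\mathcal D$, away from all the poles. Since $\Phi$ is closed, the change is zero.
\end{proof}

Expand each $\dd\psi_j=\kappa\,\dd\chi+\chi\,\dd\kappa$. This gives $Q_d=\pm\det M\sum_A\mathcal I_A$, where $A$ is the set of indices at which we take $\kappa\,\dd\chi$, and $\mathcal I_A$ includes the factor $(2\pi)^{-d}$. On the support of the integrand of $\mathcal I_A$, all $|y_j|\ge\rho/2$, and
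\begin{equation}\label{Support}
-\lambda\le u_j\le-\lambda/2\quad(j\in A),\qquad\qquad
|y_j|\le\rho,\ \ u_j\ge-\lambda\quad(j\notin A).
\end{equation}

\subsection{Estimating Each Piece}\label{Pieces}

Let $h_j=\dist(j,A)$, with $h_j=\infty$ if $A$ is empty, and let $\omega_j=\rho+e^{-\gamma h_j/2}$. We first show that the variables far from $A$ are pinned to the critical point.

\begin{lemma}\label{Pinned}
For $\lambda$ small and $d$ large, on the support of the integrand of $\mathcal I_A$ we have
\[
|\theta_j|\le C\omega_j\quad(j\notin A),\qquad\qquad
|e^{-if\cdot\theta}|\le C\exp\Bigl(-c\lambda\sum_{l\in A}l\Bigr).
\]
\end{lemma}

\begin{proof}
Let $G$ be the complement of $A$, and take $\alpha_j\in(-\pi,\pi]$. For $j\in G$, \eqref{Basic} and \eqref{Support} imply
\begin{equation}\label{Rough}
u_j\le C\lambda^2,\qquad|\theta_j|\le C\sqrt\lambda .
\end{equation}
In $y_j=\sum_{e\ni j}\nu_e(1-e^{iv_e\cdot\theta})$, the edges that meet $A$ have area at least $h_j$, and contribute $O(e^{-\gamma h_j})$. For any other edge $(I,w)$, \eqref{Rough} gives
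\[
\nu_e(1-e^{iv_e\cdot\theta})=-i\nu_e^0\,v_e\cdot\theta+O\Bigl(\sqrt\lambda\,e^{-2\gamma|e|}\max_{l\in I}|\theta_l|\Bigr).
\]
Summing over edges, we obtain
\[
|(M^0_{GG}\theta_G)_j|\le\rho+Ce^{-\gamma h_j}+C\sqrt\lambda\sum_{l\in G}e^{-\gamma|j-l|}|\theta_l| .
\]
Because $\omega_l\le e^{\gamma|j-l|/2}\omega_j$, a matrix with entries $O(e^{-\gamma|j-l|})$ is bounded for the norm $\max_j|x_j|/\omega_j$. By Lemma \ref{Crit}(b), the norm $\Theta$ of $\theta_G$ satisfies $\Theta\le C+C\sqrt\lambda\,\Theta$. So $\Theta\le C$, which is the first claim.

It follows that $|\sigma_j|\le C\omega_j$ for all $j$, and so $|u_j|\le C\omega_j$. Interpolating with \eqref{Rough} gives $u_j\le C\rho+C\lambda^{3/2}e^{-\gamma h_j/8}$ for $j\in G$. Now $\log|e^{-if\cdot\theta}|=f\cdot\sigma=n\cdot u$, and Lemma \ref{Direction} yields
\[
n\cdot u\le-c\lambda\sum_{l\in A}l+C\lambda^{3/2}\sum_{l\in A}l+Cd^2\rho .
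\]
For small $\lambda$, the first term absorbs the second.
\end{proof}

We fix such a $\lambda$. Far from $A$, we can now use the $y_j$ as coordinates, and the integral becomes a product.

\begin{lemma}\label{Size}
For large $d$, we have $|\mathcal I_A\det M|\le C\prod_{l\in A}\exp(C\log^2d-cl)$.
\end{lemma}

\begin{proof}
Let $r=6\gamma^{-1}\log d$, let $X=\{j:h_j\le2r\}$, and let $Y$ be its complement. Then $|X|\le(4r+1)|A|$. By Lemma \ref{Pinned}, on the support we have
\begin{equation}\label{Tiny}
|\theta_l|\le C\rho\quad\text{whenever }h_l\ge r.
\end{equation}
Let $J=i\,\partial y/\partial\theta$, so that $J_{jl}=\sum_{e\ni j,l}w\nu_ee^{iv_e\cdot\theta}$. Whenever \eqref{Tiny} holds and $\|\sigma\|_\infty\le C\lambda$, each row $j\in Y$ of $J-M$ has $\ell^1$-norm $O(\rho)$. Indeed, the edges through $j$ of area at most $r$ involve only variables satisfying \eqref{Tiny}, and the others contribute $O(e^{-\gamma r})$.

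Only the $\dd\bar\theta$ components of $\dd\psi_j$ survive in Lemma \ref{Stokes}. With respect to Lebesgue measure, the integrand of $\mathcal I_A$ is therefore bounded by
\[
|e^{-if\cdot\theta}|\,|\det\tilde J|\prod_{j\in A}\frac{\chi'(u_j)}{2\pi|y_j|}\prod_{j\notin A}\frac{\kappa'(|y_j|)}{2\pi|y_j|},
\]
where $\tilde J$ is $J$ with its rows in $A$ replaced by those of $M^0$. The rows of $\tilde JM^{-1}$ have Euclidean norm $1+O(\rho)$ in $Y$, and at most $C$ in $X$. Hadamard's inequality gives $|\det\tilde J|\le2C^{|X|}|\det M|$. Each factor with $j\in X$ is at most $C\rho^{-2}$, and the range of $\theta_X$ has volume at most $C^{|X|}$.

Fix $\theta_X$ in the projection of the support. The remaining variables $\theta_Y$ lie in the polydisc given by \eqref{Tiny}, where $J_{YY}-M_{YY}$ has operator norm $O(\sqrt d\,\rho)$. So $\theta_Y\mapsto y_Y$ is injective there, and $|\det J_{YY}|\ge\frac12|\det M_{YY}|$. Changing variables, the integral over $\theta_Y$ of the factors with $j\in Y$ is at most
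\[
\frac4{|\det M_{YY}|^2}\prod_{j\in Y}\int_{\mathbb C}\frac{\kappa'(|y_j|)}{2\pi|y_j|}\,\dd^2y_j=\frac4{|\det M_{YY}|^2}.
\]
Each one-variable integral here is exactly $1$, so nothing is lost in these variables. Finally, $\det M/\det M_{YY}$ is the determinant of a Schur complement of size $|X|$ and bounded norm, so its modulus is at most $C^{|X|}$. Altogether,
\[
|\mathcal I_A\det M|\le C(C\rho^{-2})^{|X|}\sup|e^{-if\cdot\theta}|,
\]
and Lemma \ref{Pinned} finishes the proof.
\end{proof}

Summing over $A$ gives
\[
|Q_d|\le C\prod_{l\ge1}\bigl(1+e^{C\log^2d-cl}\bigr)\le\exp(C\log^4d).
\]
This completes the proof of Lemma \ref{Key}.

\section{Analyzing the Generating Polynomial}\label{Analysis}

\subsection{From the Upper Bound to an Asymptotic Formula}

Taylor coefficients at the origin, together with a bound on a complex neighborhood, control a function along the whole interval. The same principle underlies Barvinok's interpolation method \cite{Bar}.

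\begin{proof}[Proof of Theorem \ref{Poly}]
Let $\varphi$ map $\Omega$ conformally onto the unit disc, with $\varphi(0)=0$. By the Schwarz lemma, a holomorphic function $F$ on $\Omega$ that vanishes to order $k$ at $0$ satisfies $|F|\le|\varphi|^k\sup|F|$. We apply this twice.

First, Lemma \ref{Key} shows that $Q_{d+1}-Q_d$ vanishes to order at least $d/4$ and has size $e^{o(d)}$. So $Q_d$ converges exponentially fast on compact subsets of $\Omega$.

Second, $\log\Gamma_d$ is a quadratic polynomial in $d$. By \eqref{Gottsche} and Lemma \ref{Key}, the third difference in $d$ of $\log R_d=\log Z_d-\log Q_d$ vanishes to order at least $d/4$. It is $O(d^2)$ by Lemma \ref{Crit}(c), and therefore it is exponentially small on compact subsets. Summing three times, we see that $\log R_d$ is a quadratic polynomial in $d$ with holomorphic coefficients, up to an exponentially small error.

Consequently there are holomorphic functions $a,b,H$ on $\Omega$ such that, on compact subsets,
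\begin{equation}\label{Form}
Z_d=e^{d^2a+db}\bigl(H+O(e^{-cd})\bigr).
\end{equation}
Here $H(0)=1$, and on $[0,T]$ the functions $a,b$ are real and $H\ge0$. Comparing Taylor coefficients with \eqref{Gottsche} as $d\to\infty$ gives the identities of power series
\[
a=\tfrac12\log\frac tq,\qquad b=\tfrac32\log\frac tq-3\log B_2,\qquad
H=\frac{(t/q)B_1^9}{(\Delta\cdot D^2G_2/q^2)^{1/2}}.
\]

It remains to show that $H$ has no zero $t_0\in(0,T]$. The polynomial $Z_d$ has nonnegative coefficients and degree less than $d^2$. So $Z_d(t_1)\le3Z_d(t_0)$ for $t_1=t_0(1+d^{-2})$. Also $d^2a+db$ changes by $O(1)$ between $t_0$ and $t_1$. If $H(t_0)=0$, then \eqref{Form} forces $H(t_1)=O(e^{-cd})$, which is impossible at a zero of finite order.

Thus $H>0$ on $[0,T]$. The identities above continue $B_2$ and $B_1$ as positive analytic functions there, and \eqref{Form} becomes Theorem \ref{Poly}. Since $T$ is arbitrary, we have also proved the first sentence of Theorem \ref{MainResult}.
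\end{proof}

\subsection{Extracting a Coefficient}

In this subsection and the next, $t$ is the value corresponding to the number $q$ in Theorem \ref{MainResult}. It lies in a fixed compact subset of $(0,T)$, for a suitable $T$, and constants may depend on that subset. We have
\begin{equation}\label{Circle}
N^{d,\delta}=\frac1{2\pi}\int_{-\pi}^\pi Z_d(te^{i\phi})\,(te^{i\phi})^{-\delta}\,\dd\phi .
\end{equation}

\begin{lemma}\label{Minor}
For each $\phi_0>0$ there is $c>0$ such that $|Z_d(te^{i\phi})|\le e^{-cd^2}Z_d(t)$ for $\phi_0\le|\phi|\le\pi$ and large $d$.
\end{lemma}

\begin{proof}
Consider the tori $|z_j|=e^sz_j(t)$ for $j<d$ and $|z_d|=z_d(t)/2$, where $-1\le s\le s_0$ and $s_0>0$ is small. On them, the moduli of the terms of $S_j(te^{i\phi},z)$ sum to at most $1+Cs_0$. For $j=d$, they sum to at most half of this.

For $j<d$, the terms $z_j$ and $4te^{i\phi}z_j^2$ have moduli bounded below. Their arguments cannot both be close to $0$ modulo $2\pi$. So for small $s_0$ we have $\re(1-S_j)\ge c$ for all $j$, on all of these tori. We may therefore move the Cauchy integral of Lemma \ref{GF} from $s=-1$ to $s=s_0$. This gives
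\[
|Z_d(te^{i\phi})|\le C^de^{-s_0\binom d2}z(t)^{-f}.
\]
Finally, $z(t)^{-f}=Z_d(t)\det M/Q_d\le C^dZ_d(t)$, because $Q_d$ converges uniformly to a positive limit.
\end{proof}

For $|\phi|\le\phi_0$, with $\phi_0$ small, Theorem \ref{Poly} applies. Since $(d+1)(d+2)/2-\delta=P+1$, we have
\[
\Gamma_d(t)t^{-\delta}=t^Pq^{-d(d+3)/2}B_2^{-3d}\cdot\frac{tB_1^9}{(\Delta\cdot D^2G_2)^{1/2}} .
\]
Now $t\,\dd/\dd t=m^{-1}D$, and our choice of $q$ makes $t^Pq^{-d(d+3)/2}$ stationary. Replacing $t$ by $te^{i\phi}$ thus changes the logarithm of this expression by
\[
-\frac{PV}{2m^2}\phi^2-\frac{3id\,D\log B_2}{m}\phi+O\bigl(|\phi|+d\phi^2+d^2|\phi|^3\bigr).
\]
As $PV\asymp d^2$, the substitution $\phi=x/d$ turns \eqref{Circle} into a Gaussian integral, with relative error $O(1/d)$. Hence
\begin{equation}\label{Saddle}
N^{d,\delta}=\Gamma_d(t)t^{-\delta}\,\frac{m}{\sqrt{2\pi PV}}\exp\left(-\frac{9d^2(D\log B_2)^2}{2PV}\right)\bigl(1+O(d^{-1})\bigr).
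\end{equation}
Since $tm=D^2G_2$, this is the formula of Theorem \ref{MainResult} for $N^{d,\delta}$.

\subsection{Removing the Reducible Curves}

Let $W_d(t)=t^{-d(d+3)/2}Z_d(t)$, so that a curve through $P$ points has weight $t^{-P}$. A reducible curve counted by $N^{d,\delta}$ is a union of nodal curves of degrees $d_1\le d_2$. By a dimension count, these pass through complementary sets of $P_1$ and $P_2$ points, where $P_i=d_i(d_i+3)/2-\delta_i$ and $\delta_i$ is the number of nodes of the $i$th curve. Put $x=d_1/d\le1/2$. Since $\binom P{P_1}\le x^{-P_1}(1-x)^{-P_2}$, we have
\begin{equation}\label{Reducible}
0\le(N^{d,\delta}-N_{g,d})\,t^{-P}\le\sum_{1\le d_1\le d/2}W_{d_1}(xt)\,W_{d_2}((1-x)t).
\end{equation}

Write $E(t)=\log(1/q)$. Theorem \ref{Poly} gives $W_k\asymp e^{Ek(k+3)/2}B_2^{-3k}$, uniformly for $k\ge1$ and on $(0,T]$. From $DG_2=\sum_ww^2/(4\sinh^2(wE/2))$, we see that $Em$ is an average of the numbers $wE\coth(wE/2)$, so $Em\ge2$. Hence $-t\,\dd\log E/\dd t=1/(Em)\le1/2$, and $E(xt)\le x^{-1/2}E(t)$. The same holds with $1-x$ in place of $x$. Also $E(xt)=O(\log d)$. Therefore
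\[
\log\frac{W_{d_1}(xt)W_{d_2}((1-x)t)}{W_d(t)}
\le\frac{d^2E(t)}2\bigl(x^{3/2}+(1-x)^{3/2}-1\bigr)+O(d_1\log d)\le-c\,d\,d_1
\]
for large $d$. The sum in \eqref{Reducible} is thus $O(e^{-cd}W_d(t))$. On the other hand, \eqref{Saddle} shows that $N^{d,\delta}t^{-P}\asymp W_d(t)/d$. This proves Theorem \ref{MainResult}. \qed

\begin{proof}[Proof of Corollary \ref{Node}]
By \eqref{Gottsche}, we may assume that $d<\delta\le cd^2$. Write $\log\Gamma_d=d^2\sum_{k\ge1}g_kt^k$, where $g_1=3(d-1)^2/d^2$ and $|g_k|\le C^k$. For small $c$, the equation $t\,\dd\log\Gamma_d/\dd t=\delta$ has a small solution $t\asymp\delta/d^2$. On the circle of this radius, the term $k=1$ dominates. So $|\Gamma_d(te^{i\phi})|\le\Gamma_d(t)e^{-c'\delta\phi^2}$ for $|\phi|\le\pi$, and in $\phi$ the logarithm has second derivative of order $\delta$ at $0$ and third derivative $O(\delta)$. Laplace's method gives $N_\delta(d)\asymp\Gamma_d(t)t^{-\delta}/\sqrt\delta$. By Theorem \ref{Poly} on the same circle, $|N^{d,\delta}-N_\delta(d)|\le Ce^{-c'd}\,\Gamma_d(t)t^{-\delta}$.
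\end{proof}

\section{Examples}\label{Examples}

\subsection{The Exponential Growth Rate}

The leading order does not involve $B_1$ or $B_2$. If $g\sim\tau d^2/2$ with $0<\tau<1$, then Theorem \ref{MainResult} gives
\[
\lim_{d\to\infty}\frac{2\log N_{g,d}}{d^2}=\min_{0<q<1}\bigl(\tau\log DG_2(q)-\log q\bigr).
\]
For curves of half the maximal genus, $\tau=1/2$, the minimum is at $q\approx0.188$. In this case $N_{g,d}^{1/d^2}$ tends to approximately $1.96$.

\subsection{The Sum of the Severi Degrees}

The sum $Z_d(1)=\sum_\delta N^{d,\delta}$ equals $1$, $4$, $49$, $2077$ and $345589$ for $d=1,\dots,5$. By Theorem \ref{Poly}, the ratio $Z_{d+1}(1)Z_{d-1}(1)/Z_d(1)^2$ tends to $1/q$, where $DG_2(q)=1$. Numerically, this limit is about $3.957$. For $d=2,3,4$, the ratios are about $3.06$, $3.46$ and $3.93$.

\section{Future Research}

The main remaining range is $g\to\infty$ with $g=o(d^2)$, which corresponds to $t\to\infty$. There the decay rate $\gamma$ tends to zero, and the Schwarz lemma no longer gives enough. The case where $g$ is proportional to $d$ would connect Theorem \ref{MainResult} with the fixed-genus results of \cite{TW,GTX}.

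G\"ottsche's formula makes sense on every smooth projective surface, so one can ask whether Theorem \ref{Poly} holds for high powers of any ample line bundle. Our method may apply to the toric surfaces that admit floor diagrams, but other surfaces would need a substitute for Lemma \ref{GF}. It would also be interesting to locate the zeros of $Z_d$. Theorem \ref{Poly} shows that they stay away from each compact part of the positive axis.

\begin{thebibliography}{99}\small

\bibitem{Bar} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions.} Springer, 2016.

\bibitem{BCK} F. Block, S. J. Colley and G. Kennedy. \emph{Computing Severi degrees with long-edge graphs.} Bull. Braz. Math. Soc. 45 (2014).

\bibitem{BM} E. Brugall\'e and G. Mikhalkin. \emph{Floor decompositions of tropical curves: the planar case.} Proc. G\"okova Geometry--Topology Conference 2008 (2009).

\bibitem{CH} L. Caporaso and J. Harris. \emph{Counting plane curves of any genus.} Invent. Math. 131 (1998).

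\bibitem{CT} J. M. Combes and L. Thomas. \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators.} Comm. Math. Phys. 34 (1973).

\bibitem{CP} Y. Cooper and R. Pandharipande. \emph{A Fock space approach to Severi degrees.} Proc. London Math. Soc. 114 (2017).

\bibitem{DI} P. Di Francesco and C. Itzykson. \emph{Quantum intersection rings.} In The Moduli Space of Curves, Progr. Math. 129 (1995).

\bibitem{FM} S. Fomin and G. Mikhalkin. \emph{Labeled floor diagrams for plane curves.} J. Eur. Math. Soc. 12 (2010).

\bibitem{Good} I. J. Good. \emph{Generalizations to several variables of Lagrange's expansion, with applications to stochastic processes.} Proc. Cambridge Philos. Soc. 56 (1960).

\bibitem{Got} L. G\"ottsche. \emph{A conjectural generating function for numbers of curves on surfaces.} Comm. Math. Phys. 196 (1998).

\bibitem{Gre} T. Greenwood. \emph{Asymptotics of bivariate analytic functions with algebraic singularities.} J. Combin. Theory Ser. A 153 (2018). arXiv:1604.04642.

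\bibitem{GTX} S. Guo, G. Tian and T. Xu. \emph{All-genus large-degree asymptotics for Gromov--Witten invariants of the projective plane.} arXiv:2608.18883.

\bibitem{KS} S. Kleiman and V. Shende. \emph{On the G\"ottsche threshold.} In A Celebration of Algebraic Geometry, Clay Math. Proc. 18 (2013).

\bibitem{KST} M. Kool, V. Shende and R. P. Thomas. \emph{A short proof of the G\"ottsche conjecture.} Geom. Topol. 15 (2011).

\bibitem{Liu} F. Liu. \emph{A combinatorial analysis of Severi degrees.} Adv. Math. 298 (2016).

\bibitem{Pas} M. Passare. \emph{A calculus for meromorphic currents.} J. Reine Angew. Math. 392 (1988).

\bibitem{PW} R. Pemantle and M. C. Wilson. \emph{Analytic Combinatorics in Several Variables.} Cambridge University Press, 2013.

\bibitem{TW} G. Tian and D. Wei. \emph{Asymptotics of enumerative invariants in $\mathbb{CP}^2$.} arXiv:1609.06425.

\bibitem{Tze} Y.-J. Tzeng. \emph{A proof of the G\"ottsche--Yau--Zaslow formula.} J. Differential Geom. 90 (2012).

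\bibitem{Zin} A. Zinger. \emph{Some conjectures on the asymptotic behavior of Gromov--Witten invariants.} arXiv:1610.02971.

\end{thebibliography}

\end{document}
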